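\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\tO}{\tilde{O}}

\title{Tight Bounds for Lipschitz Decompositions of Finite $\ell_p$ Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal Lipschitz decomposition parameter of $n$-point subsets of $\ell_p$, up to universal constant factors, for every $p\in[1,\infty]$.
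For $p\ge2$ it is $\Theta(\sqrt{\min\{p,\log n\}\cdot\log n})$, which improves on the bounds $O(\log^{1-1/p}n)$ of Krauthgamer and Petruschka [SoCG 2025] and $O(p^2\sqrt{\log n})$ of Naor and Ren [SODA 2026].
For $p\le 2$ it is $\Theta(\log^{1/p}n)$, which proves a conjecture of Naor [SODA 2017].
We also find the tight bound when the dimension is restricted, and extend the upper bounds to doubling subsets.
The case $p\ge2$ rests on a general result: an $n$-point metric with Markov type $2$ constant $M$ has decomposition parameter $O(M\sqrt{\log n})$.
Improved geometric spanners and distance labeling schemes follow.
\end{abstract}

\section{Introduction}

Many algorithms on metric spaces begin by cutting the input at random into pieces of small diameter.
Their guarantees depend on how rarely two nearby points are cut apart, which is measured by the following notion, also known as separating decomposition.

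\begin{definition}[Lipschitz decomposition \cite{Bar96}]
A \emph{$(\beta,\Delta)$-Lipschitz decomposition} of a finite metric $(X,\rho)$ is a random partition $P$ of $X$ such that
\begin{enumerate}
\item all clusters of $P$ always have diameter at most $\Delta$; and
\item $\Pr[P(x)\ne P(y)]\le\beta\cdot\rho(x,y)/\Delta$ for all $x,y\in X$, where $P(x)$ is the cluster of $x$.
\end{enumerate}
\end{definition}

The \emph{decomposition parameter} $\beta^*(X)$ is the infimum of those $\beta\ge1$ for which such a decomposition exists for every $\Delta>0$.
For an infinite space $\mathcal M$ and $n\ge2$, let $\beta^*_n(\mathcal M)$ be the supremum of $\beta^*(X)$ over $X\subseteq\mathcal M$ with $|X|\le n$.%
\footnote{We write $\log$ for the base-$2$ logarithm. Constants hidden by $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ are universal, and in particular independent of $p$. The notation $\tO(\cdot)$ also hides powers of $\log n$.}

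Three values of $p$ are classical: $\beta_n^*(\ell_1)$ and $\beta^*_n(\ell_\infty)$ are $\Theta(\log n)$, and $\beta^*_n(\ell_2)=\Theta(\sqrt{\log n})$ \cite{Bar96,CCG98}.
For $2<p<\infty$, Krauthgamer and Petruschka \cite{KP25} were the first to beat $O(\log n)$, by proving $\beta^*_n(\ell_p)=O(\log^{1-1/p}n)$.
Their argument sends bounded pieces of $\ell_p$ to $\ell_2$ by the Mazur map.
Recursive versions of it gave $O(p^4\sqrt{\log n})$, due to Krauthgamer, Petruschka and Sapir \cite{KPS25}, and $O(p^2\sqrt{\log n})$, due to Naor and Ren \cite{NR26}.
The latter is the best bound we know of, and it is no better than $O(\log n)$ once $p\ge\log^{1/4}n$.
It was noted in \cite{KPS25} that the factor depending on $p$ cannot be $o(\sqrt p)$, because of the case $p=\log n$.

For $1<p<2$, the known bounds are $\Omega(\log^{1/p}n)$ \cite{CCG98} and $O(\frac1{p-1}\log^{1/p}n)$ \cite{LN03,Nao17}.
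Naor conjectured that the factor $\frac1{p-1}$ is unnecessary \cite[Conjecture 1]{Nao17}, see also \cite{Nao24}.
Finally, if the dimension $d$ is bounded and the number of points is not, the optimal parameter in $\ell_p^d$ is $\Theta(d^{\max\{1/2,1/p\}})$ \cite{CCG98,Nao24}.
These results leave the following question.

\begin{question}
What is the order of $\beta^*_n(\ell_p)$ as a function of both $n$ and $p$? More generally, what is the order of $\beta^*_n(\ell_p^d)$ as a function of $n$, $p$ and $d$?
\end{question}

We answer it for all values of the parameters; see Table~\ref{tab:bounds}.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|ll|l|}
\hline
Family of metrics & Previous upper bound & & This paper\\
\hline\hline
$n$ points in $\ell_p$, $2\le p\le\log n$ & $O(\log^{1-1/p}n)$ & \cite{KP25} & $\Theta(\sqrt{p\log n})$\\
 & $O(p^4\sqrt{\log n})$ & \cite{KPS25} & \\
 & $O(p^2\sqrt{\log n})$ & \cite{NR26} & \\
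\hline
$n$ points in $\ell_p$, $1<p<2$ & $O(\frac1{p-1}\log^{1/p}n)$ & \cite{LN03,Nao17} & $\Theta(\log^{1/p}n)$\\
\hline
$\lambda$-doubling in $\ell_p$, $2\le p\le\log\lambda$ & $O(p^2\sqrt{\log p\cdot\log\lambda})$ & \cite{NR26} & $\Theta(\sqrt{p\log\lambda})$\\
\hline
$\lambda$-doubling in $\ell_p$, $1<p<2$ & $O(\log\lambda)$ & \cite{GKL03} & $\Theta(\log^{1/p}\lambda)$\\
\hline
\end{tabular}
\caption{Decomposition parameters of finite subsets of $\ell_p$.}
\label{tab:bounds}
\end{table}

\subsection{Our Results}

Our main theorem is a tight bound in all three parameters.

\begin{theorem}\label{thm:main}
Let $p\in[1,\infty]$, $n\ge2$ and $d\ge1$, and put $k:=\min\{d,\log n\}$. Then
\[
\beta^*_n(\ell_p^d)=
\begin{cases}
\Theta\big(k^{1/p}\big) & \text{if } 1\le p\le2,\\[3pt]
\Theta\Big(\sqrt{k\cdot\min\{p,\ k,\ \log(2d/k)\}}\Big) & \text{if } 2\le p\le\infty.
\end{cases}
\]
Moreover, $\beta^*_n(\ell_p)=\Theta(\log^{1/p}n)$ for $p\le2$, and $\beta^*_n(\ell_p)=\Theta(\sqrt{\min\{p,\log n\}\cdot\log n})$ for $p\ge2$.
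\end{theorem}

In particular, for $p=p(n)\ge2$, subsets of $\ell_p$ decompose asymptotically better than general metrics exactly when $p=o(\log n)$.
The upper bounds are proved in Sections~\ref{sec:large} and~\ref{sec:small}, and the lower bounds in Section~\ref{sec:lower}.

\subparagraph*{Doubling Subsets.}
For $\lambda\ge2$, a metric is \emph{$\lambda$-doubling} if each of its balls can be covered by $\lambda$ balls of half the radius.
Every such finite metric has $\beta^*=O(\log\lambda)$ \cite{GKL03}.
A set of at most $n$ points in a $d$-dimensional normed space is $\min\{n,5^d\}$-doubling, by a volume argument, so for such a set we may take $\log\lambda=O(k)$.
We prove our upper bounds in terms of $\lambda$.

\begin{theorem}\label{thm:doubling}
Let $X\subset\ell_p$ be finite and $\lambda$-doubling.
Then $\beta^*(X)=O(\log^{1/p}\lambda)$ if $1\le p\le2$, and $\beta^*(X)=O(\sqrt{p\log\lambda})$ if $2\le p<\infty$.
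\end{theorem}

\subparagraph*{Markov Type.}
For $p\ge2$ we use no Mazur map and no embedding into $\ell_2$.
All we need from $\ell_p$ is that reversible random walks in it move diffusively.
Following Ball \cite{Bal92}, a metric $(X,\rho)$ has \emph{Markov type $2$ with constant $M\ge1$} if every stationary reversible Markov chain $(Z_i)_{i\ge0}$ on a finite set $\Omega$ and every $f:\Omega\to X$ satisfy
\[
\forall i\ge1,\qquad \EE\rho(f(Z_0),f(Z_i))^2\le M^2\, i\cdot\EE\rho(f(Z_0),f(Z_1))^2 .
\]

\begin{theorem}\label{thm:markov}
If a finite $\lambda$-doubling metric $X$ has Markov type $2$ with constant $M$, then $\beta^*(X)\le200M\sqrt{\ln(2\lambda)}$.
\end{theorem}

This applies also to other spaces of Markov type $2$, such as $2$-uniformly smooth normed spaces \cite{NPSS06} and Alexandrov spaces of nonnegative curvature \cite{Oht09}.

\subparagraph*{Geometric Spanners.}
A \emph{$t$-spanner} of $(X,\rho)$ is a graph on $X$, with edge lengths given by $\rho$, whose shortest-path distances are at most $t$ times those of $\rho$.
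Its \emph{lightness} is its total length divided by that of a minimum spanning tree.

\begin{theorem}\label{thm:spanner}
Let $2\le p\le\log n$ and $t\ge1$.
Every $n$-point subset of $\ell_p$ has an $O(\sqrt p\cdot t)$-spanner with $\tO(n^{1+1/t^2})$ edges and lightness $\tO(n^{1/t^2})$.
\end{theorem}

This tradeoff was known for $p=2$ \cite{HIS13,FN22} and for every fixed $p$ \cite{KPS25}; what is new is the factor $\sqrt p$.
The proof is in Section~\ref{sec:capped}.
An application to distance labeling appears in Section~\ref{sec:labeling}.

\subsection{Related Work}

Several of our ingredients come from other settings.
Obtaining a random partition from a fractional assignment of points to centers goes back to Kleinberg and Tardos \cite{KT02}, and was used for metric decompositions in \cite{KR11}.
Andoni, Naor, Nikolov, Razenshteyn and Waingarten \cite{ANNRW18} combined sparse cuts with the minimax theorem to get data-dependent partitions from nonlinear spectral gaps.
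Finding small sparse cuts among the level sets of a random walk is familiar from small-set expansion \cite{ABS15}.
The fact that slow entropy growth makes walks from adjacent points close in total variation was developed for the study of harmonic functions \cite{EK10,BDKY15}.
Ding, Lee and Peres \cite{DLP13} went in the direction opposite to Theorem~\ref{thm:markov}, and derived Markov type $2$ from padded decompositions.

For $p<2$, we follow Lee and Naor \cite{LN03,LN05} in using a random map into Euclidean space.
Their map is built from $p$-stable variables, as in \cite{MP84}, and we replace it with a nonlinear one.
The dependence on $d$ uses the ``spherical cubes'' of \cite{KORW08,AK09}.

\section{Decompositions and Spanners in $\ell_p$ for $p\ge2$}\label{sec:large}

Section~\ref{sec:soft} reduces Lipschitz decomposition to a fractional problem, which is used again for $p<2$.
Section~\ref{sec:markov} solves this problem by a random walk, Section~\ref{sec:dim} brings in the dimension, and Section~\ref{sec:capped} treats spanners.

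\subsection{From Soft Clusterings to Lipschitz Decompositions}\label{sec:soft}

A \emph{weighting} of a finite metric $(X,\rho)$ is a symmetric function $w:X\times X\to[0,\infty)$ that vanishes on the diagonal and satisfies $\sum_{x,y}w(x,y)\rho(x,y)=1$.
Sums over $x,y$ always range over ordered pairs.
A weighting defines the probability distribution $\mu(x):=\sum_yw(x,y)\rho(x,y)$ on $X$.

\begin{definition}
An \emph{$(L,r)$-soft clustering} for a weighting $w$ is a family $(u_x)_{x\in X}$ of probability distributions on $X$ such that
\begin{enumerate}
\item[(S1)] $\sum_{x,y}w(x,y)\|u_x-u_y\|_1\le L/r$; and
\item[(S2)] if $x$ is drawn from $\mu$ and then $z$ from $u_x$, then $\Pr[\rho(x,z)\le r]\ge\frac12$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:round}
If every weighting of $X$ has an $(L,r)$-soft clustering, then $X$ has an $(8(L+1),4r)$-Lipschitz decomposition.
\end{lemma}

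\begin{proof}
Write $w(\partial S):=\sum_{x\in S,\,y\notin S}w(x,y)$.
We first show that for every weighting $w$ there is $S\subseteq X$ with
\begin{equation}\label{eq:cut}
\diam(S)\le4r,\qquad \mu(S)>0,\qquad w(\partial S)\le\tfrac{L+1}{r}\,\mu(S).
\end{equation}
Let $\chi(s):=\min\{1,\max\{0,2-s/r\}\}$ and $f_z(x):=u_x(z)\,\chi(\rho(x,z))$.
As $\chi$ takes values in $[0,1]$ and is $\frac1r$-Lipschitz, we have $\sum_z|f_z(x)-f_z(y)|\le\|u_x-u_y\|_1+\rho(x,y)/r$.
For $\theta\in(0,1)$, the set $S_{z,\theta}:=\{x:f_z(x)>\theta\}$ lies in the ball of radius $2r$ around $z$.
By (S1) and (S2), respectively,
\begin{align*}
\sum_z\int_0^1w(\partial S_{z,\theta})\,d\theta&=\frac12\sum_{x,y}w(x,y)\sum_z|f_z(x)-f_z(y)|\le\frac{L+1}{2r},\\
\sum_z\int_0^1\mu(S_{z,\theta})\,d\theta&=\sum_{x}\mu(x)\sum_zf_z(x)\ge\frac12 .
\end{align*}
Hence some $S_{z,\theta}$ satisfies \eqref{eq:cut}.

Next, fix $w$ and build a partition $P$ as follows.
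Let $Y$ be the set of points not yet clustered, initially $X$.
While $w\cdot\mathbf 1_{Y\times Y}$ is nonzero, it is a multiple of a weighting, so it has a set $S$ as in \eqref{eq:cut}; make the nonempty set $S\cap Y$ a cluster.
The points left at the end become singletons.
Since \eqref{eq:cut} is invariant under scaling $w$, the weight between the new cluster and the rest of $Y$ is at most $\frac{L+1}r\mu(S\cap Y)$, where $\mu$ comes from the original $w$.
Summing over the clusters,
\[
\sum_{x,y}w(x,y)\,\mathbf 1[P(x)\ne P(y)]\le\frac{2(L+1)}r .
\]

Finally, consider the zero-sum game in which one player picks a partition $P$ into clusters of diameter at most $4r$, the other picks two distinct points $x,y$, and the first player pays $\mathbf 1[P(x)\ne P(y)]/\rho(x,y)$.
Every symmetric distribution on pairs has the form $w\cdot\rho$ for a weighting $w$, so the value of the game is at most $2(L+1)/r$.
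The minimax theorem now gives the required random partition.
\end{proof}

Our centers $z$ will come from an \emph{$r_0$-net}, that is, a maximal set $N\subseteq X$ with all pairwise distances larger than $r_0$.
Every point of $X$ is within distance $r_0$ of $N$.
A ball of radius $r_0/2$ contains at most one point of $N$, so if $X$ is $\lambda$-doubling, then
\begin{equation}\label{eq:net}
\forall x\in X,\ j\in\{0,1,2,\dots\},\qquad |\{z\in N:\rho(x,z)\le2^jr_0\}|\le\lambda^{j+1}.
\end{equation}

\subsection{Lipschitz Decomposition via Markov Type}\label{sec:markov}

Here is the idea, in the case where all weighted pairs are at the same distance $\ell$.
Run the random walk given by the weights.
By Markov type, it typically stays within distance $r$ of its start for $T\approx(r/M\ell)^2$ steps.
Its entropy never exceeds $\ln n$, so in one of these steps the entropy grows by at most $\frac{\ln n}{T}$.
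At that time, walks started from the two ends of a typical edge are at total variation distance $O(\sqrt{\ln n/T})=O(M\sqrt{\ln n}\cdot\ell/r)$.
Their laws thus form a soft clustering.
To handle unequal lengths, we use a very lazy walk that crosses short edges at a higher rate.

We need three tools. The first is the Markov type of $\ell_p$.

\begin{theorem}[{\cite{NPSS06}}]\label{thm:npss}
For $2\le p<\infty$, the space $\ell_p$ has Markov type $2$ with constant $4\sqrt{p-1}$.
\end{theorem}

The second is Pinsker's inequality, $\|u-u'\|_1^2\le2\KL(u\|u')$.
Here the relative entropy $\KL$, and the entropy $H$ below, are measured in nats.
The third is a standard identity, see e.g.\ \cite{BDKY15}.

\begin{lemma}\label{lem:entropy}
Let $(Z_i)_{i\ge0}$ be a stationary Markov chain on a finite set, and let $\sigma$ be a function on that set.
Let $u^i_x$ be the law of $\sigma(Z_i)$ given $Z_0=x$, and let $h_i:=\EE H(u^i_{Z_0})$.
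Then for every $T\ge1$ there is $i\in\{0,\dots,T-1\}$ with $\EE\KL(u^i_{Z_1}\|u^{i+1}_{Z_0})\le h_T/T$.
\end{lemma}

\begin{proof}
We have $\EE[u^i_{Z_1}\mid Z_0]=u^{i+1}_{Z_0}$, and $Z_1$ has the same law as $Z_0$. Therefore
\[
\EE\KL(u^i_{Z_1}\|u^{i+1}_{Z_0})=\EE\sum_zu^i_{Z_1}(z)\ln u^i_{Z_1}(z)-\EE\sum_zu^{i+1}_{Z_0}(z)\ln u^{i+1}_{Z_0}(z)=h_{i+1}-h_i .
\]
Sum over $i<T$ and use $h_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:markov}]
Fix $r>0$ and a weighting $w$.
Let $N$ be an $r_0$-net for $r_0:=r/4$, and let $\sigma:X\to N$ map each point to a nearest net point.
For an integer $T$, put $\varepsilon:=r_0^2/(M^2T)$.
Define a Markov chain on the support of $\mu$ by $Z_0\sim\mu$ and
\[
\Pr[Z_1=y\mid Z_0=x]:=\varepsilon\cdot\frac{w(x,y)}{\mu(x)\rho(x,y)}\qquad\text{for }y\ne x ,
\]
staying at $x$ with the remaining probability.
Take $T$ so large that this remaining probability is at least $\frac12$ for every $x$.
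For $x\neq y$, the probability that $(Z_0,Z_1)=(x,y)$ is $\varepsilon w(x,y)/\rho(x,y)$.
This is symmetric, so the chain is stationary and reversible, and $\EE\rho(Z_0,Z_1)^2=\varepsilon$.
By Markov type, for all $i\le T$,
\begin{equation}\label{eq:speed}
\EE\rho(Z_0,\sigma(Z_i))\le M\sqrt{i\varepsilon}+r_0\le2r_0 .
\end{equation}

Let $u^i_x$ and $h_i$ be as in Lemma~\ref{lem:entropy}. We bound $h_T$.
Let $j(x,z)$ be the least integer $j\ge0$ with $\rho(x,z)\le2^jr_0$, and note that $j(x,z)\le\rho(x,z)/r_0$.
By \eqref{eq:net}, the numbers $a_x(z):=(2\lambda)^{-j(x,z)-1}$ satisfy $\sum_{z\in N}a_x(z)\le1$.
Gibbs' inequality gives $H(u^T_x)\le\sum_zu^T_x(z)\ln(1/a_x(z))$, and so by \eqref{eq:speed},
\[
h_T\le\ln(2\lambda)\cdot\Big(1+\frac{\EE\rho(Z_0,\sigma(Z_T))}{r_0}\Big)\le3\ln(2\lambda).
\]

Put $\delta:=3\ln(2\lambda)/T$.
By Lemma~\ref{lem:entropy} and Pinsker's inequality, some $i<T$ satisfies $\EE\|u^i_{Z_1}-u^{i+1}_{Z_0}\|_1^2\le2\delta$.
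Given $Z_0$, we have $Z_1=Z_0$ with probability at least $\frac12$, hence also $\EE\|u^i_{Z_0}-u^{i+1}_{Z_0}\|_1^2\le4\delta$.
Set $u_x:=u^i_x$ on the support of $\mu$, and choose $u_x$ arbitrarily elsewhere.
By the triangle inequality,
\[
\varepsilon\sum_{x\ne y}\frac{w(x,y)}{\rho(x,y)}\|u_x-u_y\|_1^2=\EE\|u_{Z_0}-u_{Z_1}\|_1^2\le2(2\delta+4\delta)=12\delta .
\]
Since $\sum_{x,y}w(x,y)\rho(x,y)=1$, the Cauchy--Schwarz inequality yields
\[
\sum_{x,y}w(x,y)\|u_x-u_y\|_1\le\sqrt{12\delta/\varepsilon}=\frac{24M\sqrt{\ln(2\lambda)}}{r}.
\]
This is (S1) with $L=24M\sqrt{\ln(2\lambda)}$, and (S2) follows from \eqref{eq:speed} by Markov's inequality.
As $r$ and $w$ were arbitrary, Lemma~\ref{lem:round} gives $\beta^*(X)\le8(L+1)\le200M\sqrt{\ln(2\lambda)}$.
\end{proof}

Theorems~\ref{thm:markov} and~\ref{thm:npss} together prove Theorem~\ref{thm:doubling} for $2\le p<\infty$.

\subsection{Dependence on the Dimension}\label{sec:dim}

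When $p$ is large compared with $\log(2d/k)$, we first decompose in $\ell_q$ for $q\approx\log(2d/k)$.
Inside a cluster, each point then has only about $k$ coordinates that are too far from the center, and a second partition takes care of them.
It uses two known lemmas, whose short proofs we include.

\begin{lemma}[Correlated sampling \cite{KT02}]\label{lem:sampling}
Let $(\nu_x)_{x\in X}$ be finitely many probability densities on a common $\sigma$-finite measure space.
There are jointly distributed random variables $\xi_x\sim\nu_x$ such that for all $x,y$ and every measurable set $A$,
\[
\Pr[\xi_x=\xi_y\in A]\ge\frac{\int_A\min\{\nu_x,\nu_y\}}{\int\max\{\nu_x,\nu_y\}} .
\]
In particular, $\Pr[\xi_x\ne\xi_y]\le\|\nu_x-\nu_y\|_1$.
\end{lemma}

\begin{proof}
Draw an infinite sequence of independent uniform points from the region under the graph of $\max_x\nu_x$.
Let $\xi_x$ be the first coordinate of the earliest point that lies under $\nu_x$.
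The earliest point under $\max\{\nu_x,\nu_y\}$ is uniform in that region.
If it lies under $\min\{\nu_x,\nu_y\}$, it determines both $\xi_x$ and $\xi_y$.
The last claim holds because the denominator is at least $1$.
\end{proof}

\begin{lemma}[{\cite{KORW08,AK09}}]\label{lem:cubes}
For every $s>0$, every finite $Y\subset\RR^d$ has a random partition into clusters of $\ell_\infty$-diameter at most $s$ that separates each pair $x,y$ with probability at most $2\pi\|x-y\|_2/s$.
\end{lemma}

\begin{proof}
Let $\psi(\xi):=\prod_j\sqrt{2/s}\cos(\pi\xi_j/s)$ on $[-\frac s2,\frac s2]^d$, and $\psi:=0$ elsewhere.
This function is Lipschitz, $\int\psi^2=1$, and $\int\partial_i\psi\,\partial_j\psi=(\pi/s)^2\mathbf 1[i=j]$.
Hence $\|\psi(\cdot-x)-\psi(\cdot-y)\|_{L_2}\le\pi\|x-y\|_2/s$.
By Cauchy--Schwarz, the densities $\nu_x:=\psi(\cdot-x)^2$ satisfy $\|\nu_x-\nu_y\|_1\le2\pi\|x-y\|_2/s$.
Apply Lemma~\ref{lem:sampling} and group the points by the value of $\xi_x$, noting that $\|\xi_x-x\|_\infty\le s/2$.
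\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main} for $p\ge2$]
The bound for $\ell_p$ follows from Theorem~\ref{thm:doubling} with $\lambda=n$ and from the general $O(\log n)$ bound.
Now let $X\subset\ell_p^d$ have at most $n$ points.
In any norm on $\RR^d$, it is $\lambda$-doubling with $\log\lambda=O(k)$.
Thus $\beta^*(X)=O(k)$ by \cite{GKL03}, and $\beta^*(X)=O(\sqrt{pk})$ by Theorem~\ref{thm:doubling}.
Let $q:=\max\{2,\log(2d/k)\}$, which is at most $2\log(2d/k)$.
It remains to prove $\beta^*(X)=O(\sqrt{qk})$, and we may assume $p>q$.

Given $\Delta>0$, put $\Delta_1:=d^{1/q-1/p}\Delta/8$ and $\tau:=d^{-1/p}\Delta/4$, and proceed as follows.
\begin{enumerate}
\item Draw an $(O(\sqrt{qk}),\Delta_1)$-Lipschitz decomposition of $X$ with respect to the $\ell_q$ norm, using Theorem~\ref{thm:doubling}.
\item In each cluster $C$ fix a point $z$, and define $g:C\to\RR^d$ by
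\[ g(x)_j:=\sign(x_j-z_j)\cdot\max\{|x_j-z_j|-\tau,\,0\}. \]
\item Partition $g(C)$ by Lemma~\ref{lem:cubes} with $s:=k^{-1/p}\Delta/2$, and output the preimages of the parts.
\end{enumerate}

For $x\in C$ we have $\|x-z\|_q\le\Delta_1$, so $g(x)$ has at most $(\Delta_1/\tau)^q=d\,2^{-q}\le k/2$ nonzero coordinates.
Hence for $x,y\in C$, the vector $g(x)-g(y)$ has at most $k$ nonzero coordinates.
Also $|g(x)_j-g(y)_j|\le|x_j-y_j|$ for every $j$.
H\"older's inequality therefore gives
\[
\|g(x)-g(y)\|_2\le k^{1/2-1/p}\|x-y\|_p\qquad\text{and}\qquad\|x-y\|_q\le d^{1/q-1/p}\|x-y\|_p .
\]
So a pair $x,y$ is separated in step 1 with probability $O(\sqrt{qk})\|x-y\|_p/\Delta$, and in step 3 with probability at most $4\pi\sqrt k\,\|x-y\|_p/\Delta$.

To bound the diameter, note that $\|x-z-g(x)\|_p\le d^{1/p}\tau=\Delta/4$ for all $x\in C$.
Two points $x,y$ of the same output cluster thus satisfy
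\[
\|x-y\|_p\le\Delta/2+k^{1/p}\|g(x)-g(y)\|_\infty\le\Delta.\qedhere
\]
\end{proof}

\subsection{Capped Decomposition and Spanners}\label{sec:capped}

The next notion is due to Filtser and Neiman \cite{FN22}, and its name to \cite{KP25}.

\begin{definition}
A finite metric admits a \emph{$(\tau,\eta)$-capped decomposition} if, for every $\Delta>0$, it has a random partition into clusters of diameter at most $\Delta$ in which any two points at distance at most $\Delta/\tau$ share a cluster with probability at least $\eta$.
\end{definition}

\begin{theorem}\label{thm:capped}
Let $(X,\rho)$ be an $n$-point metric that has Markov type $2$ with constant $M$, and let $t\ge1$.
Then $X$ admits an $(11Mt,\frac1{8e^4}n^{-1/t^2})$-capped decomposition.
\end{theorem}

\begin{proof}
Scale so that $\Delta=11Mt$.
Put $T:=\lceil4t^2\rceil$, $R:=2M\sqrt T$ and $\Gamma:=e^4n^{1/t^2}$, and note that $2(R+1)\le\Delta$.
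Let $w$ be a symmetric probability distribution on pairs at distance at most $1$.
By the minimax theorem, it suffices to find a random partition into clusters of diameter at most $\Delta$ that keeps a pair $(x,y)\sim w$ together with probability at least $\frac1{8\Gamma}$.

Consider the stationary reversible chain with $(Z_0,Z_1)\sim w$, and apply Lemma~\ref{lem:entropy} with $\sigma$ the identity.
As $h_T\le\ln n$, there is $i<T$ for which $\Lambda:=u^i_{Z_1}(Z_{i+1})/u^{i+1}_{Z_0}(Z_{i+1})$ satisfies $\EE\ln\Lambda\le\frac{\ln n}T$.
We also have $\EE[1/\Lambda]\le1$ and $\max\{\ln\Lambda,0\}\le\ln\Lambda+1/\Lambda$, so Markov's inequality gives $\Pr[\Lambda>\Gamma]\le\frac14$.
By Markov type, $\Pr[\rho(Z_1,Z_{i+1})>R]\le\frac14$.
Consequently, the sets
\[
A_{x,y}:=\{z:\ \rho(y,z)\le R\ \text{ and }\ u^i_y(z)\le\Gamma u^{i+1}_x(z)\}
\]
satisfy $\EE_{(x,y)\sim w}u^i_y(A_{x,y})\ge\frac12$.

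Apply Lemma~\ref{lem:sampling} to $\nu_x:=\frac12(u^i_x+u^{i+1}_x)$, where $x$ ranges over the states of the chain.
Group the points that have $\rho(x,\xi_x)\le R+1$ by the value of $\xi_x$, and make all other points singletons.
The clusters have diameter at most $\Delta$.
A pair $(x,y)$ in the support of $w$ stays together whenever $\xi_x=\xi_y\in A_{x,y}$.
On $A_{x,y}$ we have $\min\{\nu_x,\nu_y\}\ge u^i_y/(2\Gamma)$, so this happens with probability at least $u^i_y(A_{x,y})/(4\Gamma)$.
Averaging over $w$ finishes the proof.
\end{proof}

\begin{theorem}[{\cite{FN22}, see also \cite{KP25}}]\label{thm:fn}
An $n$-point metric that admits a $(\tau,\eta)$-capped decomposition, $\tau\ge2$, has an $O(\tau)$-spanner with $O(\frac n\eta\log n\log\tau)$ edges and lightness $O(\frac\tau\eta\log^2n)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:spanner}]
We may assume $t\le\sqrt{\log n}$, since beyond this value the claim only gets weaker.
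Combine Theorems~\ref{thm:npss}, \ref{thm:capped} and~\ref{thm:fn}, with $\tau=44\sqrt p\cdot t=O(\log n)$.
\end{proof}

\section{Decompositions in $\ell_p$ for $p\in(1,2)$}\label{sec:small}

The factor $\frac1{p-1}$ in the earlier bound is the mean absolute value of a $p$-stable variable, and it comes from a geometric sum over scales.
We replace linear projections by \emph{ramps}, which rise from $0$ to $1$ along a short interval of one coordinate.
Two far points are told apart by ramps of every smaller scale, so the same geometric sum now also works in our favor.
We can therefore thin out the ramps by a factor of $p-1$, which cancels the loss.

\begin{lemma}\label{lem:ramps}
Let $1<p<2$ and $K>0$, and let $X\subset\ell_p$ be finite.
There is a random map $F:X\to\RR^{|X|}$ such that for all $x,y\in X$, the distance $D:=\|F(x)-F(y)\|_2$ satisfies
\[
\text{(a) }\EE D\le2K^{1/p}\|x-y\|_p,\qquad
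\text{(b) }\EE D^2\le K\|x-y\|_p^p,\qquad
\text{(c) }\EE e^{-D^2/8}\le e^{-K\|x-y\|_p^p/16}.
\]
\end{lemma}

\begin{proof}
For $a\in\RR$ and $s>0$, define the ramp $\phi_{a,s}(\xi):=\min\{1,\max\{0,(\xi-a)/s\}\}$.
Let $c_p:=(p-1)(2-p)$.
Let $\Pi$ be a Poisson process on triples $(j,a,s)\in\mathbb N\times\RR\times(0,\infty)$ whose intensity $\nu$ is $Kc_p\,s^{p-2}\,da\,ds$ for each $j$.
Define
\[
F(x):=\big(\phi_{a,s}(x_j)-\phi_{a,s}(0)\big)_{(j,a,s)\in\Pi}.
\]

Fix $x\ne y$ in $\ell_p$, and let $v_j:=|x_j-y_j|$ and $\delta=\delta(j,a,s):=|\phi_{a,s}(x_j)-\phi_{a,s}(y_j)|$, so that $D^2=\sum_\Pi\delta^2$.
Observe that $s\delta$ is the length of the intersection of $[a,a+s]$ with the interval between $x_j$ and $y_j$.
As a function of $a$, the graph of $\delta$ is a trapezoid of height $\min\{1,v_j/s\}$, with a plateau of length $|v_j-s|$ and two slopes of width $\min\{v_j,s\}$.
It follows that
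\begin{equation}\label{eq:trapezoid}
\int\delta\,da=v_j,\qquad\tfrac23\,v_j\min\{1,v_j/s\}\le\int\delta^2\,da\le v_j\min\{1,v_j/s\}.
\end{equation}
Since $\int_0^\infty v_j\min\{1,v_j/s\}\,s^{p-2}\,ds=\big(\frac1{p-1}+\frac1{2-p}\big)v_j^p=v_j^p/c_p$, we get
\[
\tfrac23K\|v\|_p^p\le\int\delta^2\,d\nu\le K\|v\|_p^p .
\]
The integral equals $\EE D^2$, which proves (b).
Taking $y=0$ also shows that each $F(x)$ is almost surely square-summable.
The span of $F(X)$ has dimension at most $|X|$, so by Gram--Schmidt we may regard $F$ as a map into $\RR^{|X|}$.

For (c), use the Laplace functional of a Poisson process and the inequality $1-e^{-\xi}\ge\frac34\xi$ for $\xi\in[0,\frac18]$:
\[
\EE e^{-D^2/8}=\exp\Big(-\int(1-e^{-\delta^2/8})\,d\nu\Big)\le\exp\Big(-\frac3{32}\int\delta^2\,d\nu\Big)\le e^{-K\|v\|_p^p/16}.
\]

For (a), put $\theta:=K^{1/p}\|v\|_p$.
Split $\Pi$ into the set $\Pi_1$ of triples with $s\le v_j/\theta$ and the set $\Pi_2$ of the others.
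By \eqref{eq:trapezoid},
\begin{align*}
\EE\sum_{\Pi_1}\delta&=Kc_p\sum_jv_j\int_0^{v_j/\theta}s^{p-2}\,ds=(2-p)K\|v\|_p^p\,\theta^{1-p}\le\theta,\\
\EE\sum_{\Pi_2}\delta^2&\le Kc_p\sum_{j:\,v_j>0}v_j^2\int_{v_j/\theta}^\infty s^{p-3}\,ds=(p-1)K\|v\|_p^p\,\theta^{2-p}\le\theta^2 .
\end{align*}
As $D\le\sum_{\Pi_1}\delta+(\sum_{\Pi_2}\delta^2)^{1/2}$, we conclude that $\EE D\le2\theta$.
\end{proof}

To get a soft clustering, we add Gaussian noise to $F(x)$ and decode the result to a net point.

\begin{proof}[Proof of Theorem~\ref{thm:doubling} for $p<2$]
The case $p=1$ is the general bound of \cite{GKL03}, so let $1<p<2$.
By Lemma~\ref{lem:round} and scaling, it suffices to construct an $(O(\log^{1/p}\lambda),r)$-soft clustering for $r=256$.
The same one will serve all weightings.

Let $N$ be a $1$-net of $X$, let $F$ be given by Lemma~\ref{lem:ramps} for $K:=\ln(2\lambda)\ge1$, and let $G$ be an independent standard Gaussian vector in $\RR^{|X|}$.
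Let $\zeta(x)$ be the point $z\in N$ that minimizes $\|F(x)+G-F(z)\|_2$, with ties broken by a fixed order, and let $u_x$ be the law of $\zeta(x)$.

Given $F$, the point $\zeta(x)$ is a function of $F(x)+G$, and this function is the same for all $x$.
By Pinsker's inequality, the densities of $F(x)+G$ and $F(y)+G$ are then at $L_1$-distance at most $\|F(x)-F(y)\|_2$.
Averaging over $F$ and using (a), we get $\|u_x-u_y\|_1\le2K^{1/p}\|x-y\|_p$.
Hence (S1) holds with $L=512K^{1/p}$.

For (S2), fix $x\in X$.
For $z\in N$, put $D_z:=\|F(x)-F(z)\|_2$ and $V_z:=\|F(x)+G-F(z)\|_2^2-\|G\|_2^2$, so that $\zeta(x)$ minimizes $V_z$.
Given $F$, the variable $V_z$ is Gaussian with mean $D_z^2$ and variance $4D_z^2$.
Choose $z_0\in N$ with $\|x-z_0\|_p\le1$.
By (b), $\EE|V_{z_0}|\le K+2\sqrt K\le3K$, and so $\Pr[V_{z_0}>12K]\le\frac14$.
On the other hand, by (c), every $z\in N$ satisfies
\[
\Pr[V_z\le12K]\le e^{3K}\EE e^{-V_z/4}=e^{3K}\EE e^{-D_z^2/8}\le e^{3K-K\|x-z\|_p^p/16}.
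\]
By \eqref{eq:net}, at most $\lambda^{j+2}\le e^{K(j+2)}$ net points have $2^j<\|x-z\|_p\le2^{j+1}$.
The probability that some $z\in N$ with $\|x-z\|_p>256$ has $V_z\le12K$ is therefore at most
\[
\sum_{j\ge8}e^{K(j+5-2^{j-4})}\le e^{-3}+e^{-18}+\cdots<\tfrac14 .
\]
If neither bad event occurs, then $\|x-\zeta(x)\|_p\le256$, which proves (S2).
\end{proof}

The upper bounds in Theorem~\ref{thm:main} for $p\le2$ follow, by taking $\log\lambda=O(k)$ in $\ell_p^d$ and $\lambda=n$ in $\ell_p$.

\section{Lower Bounds}\label{sec:lower}

Our hard instances are linear images of the hypercube in which edges are short and every set of small diameter is exponentially small.
We use the edge-isoperimetric inequality \cite{Har64}: at least $|S|\log(2^m/|S|)$ hypercube edges leave any nonempty $S\subseteq\{\pm1\}^m$.

\begin{lemma}\label{lem:lower}
Let $U$ be an orthogonal map of $\RR^m$ and let $\kappa>0$.
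Let $A:\RR^m\to\ell_p^d$ be a linear map with $\|Ae_i\|_p\le1$ for every standard basis vector $e_i$, and $\|Av\|_p\ge\kappa\|Uv\|_1$ for all $v$.
Then $X:=A(\{\pm1\}^m)$ has $\beta^*(X)\ge\kappa m/8000$.
\end{lemma}

\begin{proof}
The map $A$ is injective, so we identify $X$ with the hypercube.
Let $\Delta:=\kappa m/250$, let $S$ be a set of diameter at most $\Delta$, and fix $x_0\in S$.
For $x\in S$ we have $\|U(x-x_0)\|_1\le m/250$.
Round each coordinate of $U(x-x_0)$ to a nearest integer.
This at most doubles its absolute value, so the result is an integer vector of $\ell_1$ norm at most $m/125$.
The number of such vectors is at most
\[
e^{5m/125}\Big(\sum_{a\in\mathbb Z}e^{-5|a|}\Big)^m\le e^{0.04m+0.014m}\le e^{m/16}.
\]
If $x$ and $x'$ are rounded to the same vector, then $\|x-x'\|_2=\|U(x-x')\|_2\le\sqrt m$, so they differ in at most $m/4$ coordinates.
By Hoeffding's inequality, a Hamming ball of radius $m/4$ has at most $2^me^{-m/8}$ points.
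Hence $|S|\le2^me^{-m/16}$, and at least $|S|m/16$ edges leave $S$.

Summing over clusters, every partition into sets of diameter at most $\Delta$ cuts at least $\frac1{16}$ of the $m2^{m-1}$ edges.
Each edge has length at most $2$, so a $(\beta,\Delta)$-Lipschitz decomposition must have $2\beta/\Delta\ge\frac1{16}$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:main}]
The bounds for $\ell_p$ follow from those for $\ell_p^d$ by taking $d=n^2$.
Since $\beta^*\ge1$, we may assume $k\ge2$.
For $p\le2$, where the bound is already known \cite{CCG98}, apply Lemma~\ref{lem:lower} with $m=\lfloor k\rfloor$, with $A$ and $U$ the identity, and with $\kappa=m^{1/p-1}$.

Now let $p\ge2$.
Put $b:=\lfloor\min\{p,k,\log(2d/k)\}\rfloor\ge1$, let $a\ge1$ be the largest power of $2$ that is at most $k/\max\{b,2\}$, and put $m:=ab$.
Then $k/4\le m\le k$, so $2^m\le n$.
Moreover, $a2^b\le\frac k2\cdot\frac{2d}k=d$.

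View $v\in\RR^m$ as an $a\times b$ matrix.
Let $W$ be an $a\times a$ Hadamard matrix with entries $\pm1$, so that $Uv:=Wv/\sqrt a$ is an orthogonal map of $\RR^m$.
Writing $(Wv)_i$ for the $i$-th row of $Wv$, define a vector $Av$ with $a2^b\le d$ coordinates by
\[
(Av)_{i,\omega}:=(a2^b)^{-1/p}\,\langle(Wv)_i,\omega\rangle,\qquad i\in\{1,\dots,a\},\ \omega\in\{\pm1\}^b .
\]
If $v$ is a standard basis vector, then all these inner products are $\pm1$, so $\|Av\|_p=1$.
For general $v$, keep for each $i$ only one coordinate $(i,\omega)$, where $\omega$ is a sign pattern of $(Wv)_i$.
Using $b\le p$, and reading the $p$-mean as a maximum if $p=\infty$, we get
\[
\|Av\|_p\ge2^{-b/p}\Big(\frac1a\sum_i\|(Wv)_i\|_1^p\Big)^{1/p}\ge\frac1{2a}\sum_i\|(Wv)_i\|_1=\frac{\|Uv\|_1}{2\sqrt a}.
\]
Lemma~\ref{lem:lower} now gives $\beta^*_n(\ell_p^d)=\Omega(m/\sqrt a)=\Omega(\sqrt{kb})$, as claimed.
\end{proof}

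Every $n$-point set is $n$-doubling, so these instances also show that Theorem~\ref{thm:doubling} is tight for all $p\le\log\lambda$.
For larger $p$, they show that the general bound $O(\log\lambda)$ is tight.

\section{Distance Labeling}\label{sec:labeling}

A distance labeling scheme with approximation $D$ gives each point a bit string, so that the distance between two points can be estimated within factor $D$ from their strings alone.
By \cite{GKL03} (a full proof is in \cite{KP25}), any family of $n$-point metrics with decomposition parameter at most $\beta$ and distances in $[1,\Delta_{\max}]$, $\Delta_{\max}\ge2$, has such a scheme with approximation $O(\beta)$ and labels of $O(\log n\log\Delta_{\max})$ bits.
Theorem~\ref{thm:main} thus yields the following.

\begin{corollary}
The $n$-point subsets of $\ell_p$ with distances in $[1,\Delta_{\max}]$ have a distance labeling scheme with labels of $O(\log n\log\Delta_{\max})$ bits.
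Its approximation is $O(\log^{1/p}n)$ for $1\le p\le2$, and $O(\sqrt{p\log n})$ for $2\le p<\infty$.
\end{corollary}

\section{Future Directions}

\subparagraph*{Lipschitz Decompositions.}
Our two upper bounds have different proofs.
They would have a common explanation if Markov type $p\in(1,2)$ with constant $M$ implied $\beta^*(X)=O(M\log^{1/p}n)$, but we do not know whether this holds.
Running time is another issue.
A decomposition within a constant factor of the optimum can be sampled in polynomial time \cite{KR11}, and it would be interesting to attain the bounds of Theorem~\ref{thm:main} in almost-linear time, as was nearly achieved for $\ell_2$ in \cite{KPP26}.

\subparagraph*{Geometric Spanners.}
Our lower bounds concern decompositions and do not apply to spanners.
It remains open whether the stretch in Theorem~\ref{thm:spanner} must grow like $\sqrt p$ throughout the range $2\le p\le\log n$.

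\end{document}
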